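\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\git}{/\!\!/}
\newcommand{\Cl}[1]{\mathrm{Ad}_{#1}\!\backslash #1}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\age}{age}
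\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Mot}{Mot}

\begin{document}

\title{The McKay correspondence for elliptic genera of non-orbifold quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{McKay correspondence, elliptic genus, orbifold Euler characteristic, integration with respect to the Euler characteristic, reductive group, stringy invariant}
\subjclass[2020]{Primary 14E16, 14L24; Secondary 58J26, 14P10, 22A22}

\begin{abstract}
Let a complex reductive group $G$ act on a smooth variety $X$ with a projective $\Q$-Gorenstein good quotient, and suppose that $X\to X\git G$ is a principal bundle in codimension one. The isotropy groups may have any dimension. We prove that the singular elliptic genus of $X\git G$ is the integral of the twisted sectors of the action, taken with respect to the Euler characteristic over the conjugacy classes of a maximal compact subgroup of $G$. This extends the McKay correspondence of Borisov and Libgober from finite groups to all reductive groups. The identity holds for log pairs and already in the Grothendieck group of coherent sheaves on the quotient, and the same argument computes the stringy motive. For a quasi-symmetric representation of a connected group, we deduce a closed formula for the stringy Euler characteristic of the quotient. Under a condition on lattice points, it counts the irreducible representations used by \v{S}penko and Van den Bergh to build a noncommutative crepant resolution.
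\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To a finite group $G$ acting on a smooth complex variety $X$, Dixon, Harvey, Vafa, and Witten \cite{DHVW} attached the number
\begin{equation}\label{eq:DHVW}
    \chi^{orb}(X,G)=\sum_{[g]\in\Cl{G}}\chi\big(X^g/C_G(g)\big).
\end{equation}
Much of its importance is due to the \emph{McKay correspondence}. If the action is free in codimension one, then $\chi^{orb}(X,G)$ depends only on the singular variety $X/G$ and equals the Euler characteristic of any crepant resolution. This was observed in examples in \cite{HH} and proved by Batyrev \cite{Batyrev} and by Denef and Loeser \cite{DL}, who refined both sides to Hodge polynomials and motives. For a linear action, it says that the Euler characteristic of a crepant resolution is the number of irreducible representations of $G$. Borisov and Libgober \cite{BL1,BL2} proved the correspondence for the two-variable elliptic genus. By a theorem of Totaro \cite{Totaro}, this genus records all Chern numbers that are invariant under classical flops.

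Gusein-Zade, Luengo, and Melle-Hern\'andez \cite{GLM} extended Equation~\eqref{eq:DHVW} to compact Lie groups by replacing the sum with an integral with respect to the Euler characteristic. Farsi and Seaton \cite{FS} identified the result with the Euler characteristic of the inertia space, proved that it is Morita invariant, and extended it to a large class of proper groupoids. One would like to know whether the McKay correspondence also survives when isotropy groups are infinite. For the invariant of \cite{GLM,FS} it does not: the ordinary double point of dimension three is a symplectic quotient by a circle for which that invariant is $0$, while its crepant resolutions have Euler characteristic $2$.

We show that the integral of \cite{GLM} is nevertheless the correct replacement for the sum, and that only the integrand has to change. Let $G$ be a reductive group with Lie algebra $\g$ and maximal compact subgroup $K$, and let $X$ be a smooth $G$-variety with a good quotient $Y=X\git G$ of dimension $d$. Suppose that $Y$ is $\Q$-Gorenstein and that $X\to Y$ is a principal bundle outside a subset of codimension at least two in $X$. When $Y$ is projective, our main result, Theorem~\ref{thm:main}, computes its singular elliptic genus as
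\begin{equation}\label{eq:introEll}
    \Ell(Y;y,q)=y^{-d/2}\int_{\Cl{K}}\ \sum_j(-1)^j\dim H^j(X^g,\EE_g)^{C_G(g)}\ d\chi([g]).
\end{equation}
Here $\EE_g$ is the series of bundles that Borisov and Libgober assign to a twisted sector, formed with $T_X-\g$ in place of the tangent bundle. The same theorem shows, without projectivity, that the stringy motive of $Y$ is
\begin{equation}\label{eq:introMot}
    \int_{\Cl{K}}\LL^{\age_g(T_X-\g)}\,\big[X^g/C_G(g)\big]\,d\chi([g]).
\end{equation}
The brackets denote the class of the quotient stack, and the locally constant function $\age_g$ is evaluated on each piece of $X^g$. When the isotropy is infinite, the integrand has poles at $\LL=1$. They cancel in the integral, whose value at $\LL=1$ is the stringy Euler characteristic.

There is earlier work on the motivic side. Satriano and Usatine \cite{SU} obtained a McKay correspondence for reductive groups in the form of a motivic integral over a space of warped arcs. Groechenig, Wyss, and Ziegler \cite{GWZ} expressed $p$-adic integrals on a quotient as limits of generating series that count points of cyclotomic inertia stacks. Limits of this kind compute Euler characteristics of polyhedra, and \eqref{eq:introMot} should be regarded as the motivic counterpart of their formula. These methods of integration do not apply to the elliptic genus. As far as we know, no McKay correspondence for it has been proved in the presence of infinite isotropy groups. The closest formula to \eqref{eq:introEll} that we know is the residue formula for gauge theories derived by path integral methods in \cite{BEHT}.

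The proof rests on the fact that a half-open interval has Euler characteristic zero. Each unstable stratum of geometric invariant theory comes with a circle that is central in a Levi subgroup. We show that the contribution of the stratum to the integrand is continuous from one side along this circle, so that it integrates to zero. The contribution itself is computed with Teleman's description of local cohomology \cite{Teleman}. Blow-ups and root constructions are then treated as variations of the semistable locus, an idea familiar from birational cobordisms \cite{Wlod}. The theorems of Kirwan \cite{Kirwan2}, Edidin and Rydh \cite{ER}, and Bergh \cite{Bergh} show that these operations lead to a resolution of $Y$. The invariance of the elliptic genus under crepant wall-crossings between manifolds is the subject of \cite{Totaro,Liu}. Here the integral is also defined on the wall, and we prove that it takes the same value there. We do not use the theorem of \cite{BL2}, so we obtain a new proof of it as well.

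The paper is arranged as follows. Section~\ref{sec:background} collects what we need about Euler integration, instability, and classes of stacks. In Section~\ref{sec:def}, we define the orbifold elliptic class and the orbifold motive of a reductive group action and prove that they are Morita invariant. Section~\ref{sec:main} proves invariance under the removal of unstable points (Theorem~\ref{thm:unstable}) and under blow-ups (Proposition~\ref{prop:blowup}), and then the McKay correspondence (Theorem~\ref{thm:main}). In Section~\ref{sec:linear}, we specialize to representations of connected groups. We express the stringy invariants of the quotient in terms of weights (Theorems~\ref{thm:weights} and \ref{thm:volume}) and obtain a count of irreducible representations (Corollary~\ref{cor:count}).

\section{Background and Definitions}\label{sec:background}

In this section, we fix conventions and recall the tools used below. Varieties are complex and quasi-projective. Neither varieties nor reductive groups are assumed to be connected.

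\subsection{Integration with respect to the Euler characteristic}

Let $\chi$ be the additive Euler characteristic of semialgebraic sets, so that an open $k$-cell has $\chi=(-1)^k$. A function $f$ from a semialgebraic set $B$ to an abelian group is \emph{constructible} if it takes finitely many values and has semialgebraic level sets. Its integral is $\int_Bf\,d\chi=\sum_a\chi(f^{-1}(a))\,a$. Fubini's theorem says that the integral can be computed by first integrating along the fibers of any semialgebraic map. The space $\Cl{K}$ of conjugacy classes of a compact Lie group $K$ is semialgebraic, as is the map $K\to\Cl{K}$. See \cite{Viro} and \cite[Section~2.2]{FS}.

\begin{lemma}[One-sided continuity]\label{lem:circle}
Let $K$ be a compact Lie group, $\lambda\colon\Sp^1\to K$ a nontrivial homomorphism with central image, and $f$ a constructible class function on $K$. Suppose that for each $h\in K$, we have $f\big(h\lambda(e^{2\pi i\epsilon})\big)=f(h)$ for all sufficiently small $\epsilon>0$. Then $\int_{\Cl{K}}f\,d\chi=0$.
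\end{lemma}
\begin{proof}
The circle acts on $\Cl{K}$ by multiplication. Choose an irreducible representation of $K$ on which $\lambda$ acts nontrivially. Its determinant is nonconstant on every orbit, so every orbit is a circle. By hypothesis, either $f$ is constant on a given orbit, or the orbit is a finite disjoint union of half-open arcs on which $f$ is constant. In both cases the integral over the orbit is zero. Now apply Fubini's theorem to the quotient by $\Sp^1$.
\end{proof}

\subsection{Good quotients and unstable strata}\label{subsec:GIT}

Fix a variety $Y$, and let $G_0(Y)$ be its Grothendieck group of coherent sheaves. Let $G$ be reductive and let $X$ be a smooth $G$-variety with an invariant morphism $p\colon X\to Y$. We say that $(X,G)$ is \emph{admissible} if it has a good quotient $X\git G$ that is projective over $Y$. In that case,
\[
    p_*^G(E)=\sum_j(-1)^j\big[(R^jp_*E)^G\big]
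\]
defines a homomorphism from the Grothendieck group of $G$-vector bundles on $X$ to $G_0(Y)$. If $g\in G$ is semisimple, then $X^g$ is smooth and $X^g\git C_G(g)\to X\git G$ is finite \cite{Luna2}. Hence $(X^g,C_G(g))$ is again admissible. We write $\Lambda_t(E)=\sum t^k\Lambda^kE$ and $\Sym_t(E)=\sum t^k\Sym^kE=\Lambda_{-t}(E)^{-1}$, and we abbreviate $\Sym_1$ to $\Sym$.

For a nontrivial homomorphism $\lambda\colon\C^*\to G$, let $L$ be its centralizer. Let $P$ be the group of $g\in G$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists, and let $\uu$ be the Lie algebra of the unipotent radical of $P$. By a \emph{stratum} of a smooth $G$-variety $X'$ over $Y$ we mean a smooth closed subvariety of the form
\[
    S=G\cdot Z^+\cong G\times_PZ^+,\qquad Z^+=\big\{x\in X':\lim_{t\to0}\lambda(t)x\in Z\big\},
\]
where $Z$ is an open $L$-invariant subset of the fixed locus of $\lambda$ and $(Z,L)$ is admissible. Let $N_+$ be the normal bundle of $Z$ in $Z^+$, and let $N_-$ be the restriction to $Z$ of the normal bundle of $S$ in $X'$. The $\lambda$-weights of $N_+$ and $\uu$ are positive, and those of $N_-$ are negative. With $\mathfrak l$ the Lie algebra of $L$, we have
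\begin{equation}\label{eq:tangent}
    (T_{X'}-\g)|_Z=(T_Z-\mathfrak l)+(N_+-\uu)+N_-.
\end{equation}

Suppose that $(X,G)$ is admissible and that $\mathcal L$ is a $G$-line bundle on $X$. A point is \emph{semistable} if some invariant section of a positive power of $\mathcal L$, defined over an open subset of $X\git G$, does not vanish there. The semistable locus $X^{ss}$ has a good quotient that is projective over $X\git G$. The Kempf--Ness stratification is a chain of invariant open sets
\begin{equation}\label{eq:KN}
    X^{ss}=X_0\subset X_1\subset\dots\subset X_n=X
\end{equation}
in which $X_j\smallsetminus X_{j-1}$ is a stratum of $X_j$; see \cite[Sections~12--13]{Kirwan1} and \cite[Section~2.1]{HL}. It is defined using a conjugation-invariant norm on one-parameter subgroups. Once this norm is fixed, the stratification is canonical. It therefore glues over an affine cover of $X\git G$ and is compatible with the components of $G$.

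The next lemma is due to Teleman \cite[Section~2]{Teleman}. We recall the argument because we use it relative to $Y$.

\begin{lemma}[Local cohomology along a stratum]\label{lem:local}
Let $S$ be a stratum of $X'$ and $E$ a $G$-vector bundle on $X'$. Then $(Rp_*R\underline{\Gamma}_SE)^G$ has bounded coherent cohomology, and its class in $G_0(Y)$ is $p_*^L(E|_Z\cdot\nu)$, where
\[
    \nu=(-1)^{\rk N_-}\det(N_-)\,\Sym(N_-)\,\Sym(N_+^*)\,\Lambda_{-1}(\uu^*).
\]
Only finitely many terms of $\nu$ contribute.
\end{lemma}
\begin{proof}
Let $N$ be the normal bundle of $S$. The complex $R\underline\Gamma_SE$ is a sheaf placed in degree $\rk N$. It has an exhaustive filtration with quotients $E|_S\otimes\det N\otimes\Sym^kN$. The invariant direct image of a bundle on $G\times_PZ^+$ is the $L$-invariant part of the $\uu$-cohomology of its direct image from $Z^+$. The Chevalley--Eilenberg complex contributes $\Lambda_{-1}(\uu^*)$. The map $Z^+\to Z$ is affine, and filtering by the order of vanishing along $Z$ contributes $\Sym(N_+^*)$. Since $N_-$, $N_+^*$, and $\uu^*$ have negative weights, these filtrations are finite in $\lambda$-weight zero.
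\end{proof}

\subsection{Classes of quotient stacks}\label{subsec:motives}

Let $\mathcal M$ be the ring obtained from the Grothendieck ring of varieties by inverting $\LL=[\C]$ and all $\LL^n-1$ and adjoining all rational powers of $\LL$. A quotient stack has a class $[X/G]\in\mathcal M$, computed as $[X\times_G\mathrm{GL}_n]/[\mathrm{GL}_n]$ for any embedding $G\subset\mathrm{GL}_n$; see \cite{BD,Ekedahl}. This class is additive over invariant locally closed decompositions. Passing to a torsor under a vector bundle of rank $k$ multiplies it by $\LL^k$.

The Bia\l ynicki-Birula fibration $Z^+\to Z$ is the spectrum of a graded algebra that is locally a polynomial algebra on generators of positive degree \cite{BB}. The subalgebras generated in degrees at most $j$ exhibit it as an equivariant tower of torsors under vector bundles. The lower central series of the unipotent radical does the same for $[Z^+/L]\to[Z^+/P]$. Hence
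\begin{equation}\label{eq:BB}
    [Z^+/P]=\LL^{\rk N_+-\dim\uu}\,[Z/L].
\end{equation}
This identity holds for the attracting set of any $L$-invariant open subset $Z$ of the fixed locus in a smooth $G$-variety. The Hodge--Deligne polynomial extends to a homomorphism $E$ on $\mathcal M$ with $E(\LL)=uv$.

\section{Orbifold elliptic classes for reductive group actions}\label{sec:def}

In this section, we define the two integrals that appear in the correspondence. We fix an irreducible normal variety $Y$ of dimension $d$ and a $\Q$-divisor $\Delta$, not necessarily effective, such that $K_Y+\Delta$ is $\Q$-Cartier.

\subsection{Crepant models}

Even when $\Delta=0$, the proof passes through group actions that carry a boundary divisor. We therefore work with the following class.

\begin{definition}[Crepant model]\label{def:model}
A \emph{crepant model} of $(Y,\Delta)$ is a triple $(X,G,D)$, together with an invariant morphism $p\colon X\to Y$, that satisfies the following conditions.
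\begin{enumerate}
\item[(i)] The pair $(X,G)$ is admissible. There is a dense open set $Y^\circ\subset Y$ whose preimage is dense in $X$ and is a principal $G$-bundle over $Y^\circ$.
\item[(ii)] We have $D=\sum_i(1-a_i)D_i$, where the $D_i$ are smooth $G$-invariant divisors meeting transversally and the $a_i$ are positive rational numbers.
\item[(iii)] We have $K_{[X/G]}+D=p^*(K_Y+\Delta)$.
\end{enumerate}
In (iii), both canonical divisors are computed from one rational $d$-form on $Y$. By (i), such a form determines an invariant rational section of $\omega_X\otimes\det\g$, and $K_{[X/G]}$ is its divisor. We call $\bigcup_iD_i$ the \emph{boundary}.
\end{definition}

\begin{example}\label{ex:models}
A crepant model with trivial group is a projective resolution of $Y$ on which the crepant pullback of $\Delta$ has simple normal crossings and coefficients less than $1$. If a finite group acts generically freely on a smooth irreducible variety $X$, then $(X,G,0)$ is a crepant model of $X/G$ with its usual branch divisor. Finally, suppose that $X$ is smooth, that $Y=X\git G$ is $\Q$-Gorenstein, and that $X\to Y$ is a principal bundle over an open set whose preimage has complement of codimension at least two. Then $(X,G,0)$ is a crepant model of $(Y,0)$.
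\end{example}

For a crepant model, put $\TT=T_X-\g$ and $\TT^{\log}=T_X(-\log\bigcup_iD_i)-\g$. In equivariant $K$-theory,
\begin{equation}\label{eq:log}
    \TT=\TT^{\log}+\sum_i\big(\OO(D_i)-\OO\big).
\end{equation}
By (iii), a power of $\det(\TT)^{-1}(D)$ is equivariantly isomorphic to a pullback from $Y$. So if a one-parameter subgroup $\lambda$ fixes a point of $X$, its weights at that point satisfy
\begin{equation}\label{eq:balanced}
    \wt_\lambda(\det\TT)+\sum_i(a_i-1)\wt_\lambda\OO(D_i)=0.
\end{equation}

\subsection{The orbifold elliptic class and the orbifold motive}

Let $(X,G,D)$ be a crepant model, $K\subset G$ a maximal compact subgroup, and $g\in K$. For a $G$-vector bundle $E$ and $s\in\R$, let $E_s\subset E|_{X^g}$ be the subbundle on which $g$ acts by $e^{2\pi is}$. Put $\age_g(E)=\sum_{0\le s<1}s\rk E_s$ and
\begin{align*}
    S_g(E)&=\prod_{s>0}\Sym_{q^s}(E_s^*)\prod_{s<0}\Sym_{q^{-s}}(E_s),\\
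    \Theta_g(E;z)&=z^{\age_g(E)}\prod_{s\ge0}\Lambda_{-zq^s}(E_s^*)\prod_{s<0}\Lambda_{-z^{-1}q^{-s}}(E_s).
\end{align*}
The products run over all real $s$ in the indicated ranges, and their coefficients are virtual $C_G(g)$-bundles on $X^g$. Both expressions are multiplicative in $E$. They extend to virtual bundles, the factor with $s=0$ being inverted as a power series in $z$. Set
\begin{equation}\label{eq:sector}
    \EE_g=S_g(\TT)\,\Theta_g(\TT^{\log};y)\prod_i\Theta_g\big(\OO(D_i)-\OO;y^{a_i}\big).
\end{equation}
The monomial factors in \eqref{eq:sector} combine to $y^{\alpha(g)}$, where
\[
    \alpha(g)=\age_g(\TT)+\sum_i(a_i-1)\age_g\OO(D_i)
\]
is a locally constant function on $X^g$. With $D_I=\bigcap_{i\in I}D_i$ and $c_i=(\LL-1)/(\LL^{a_i}-1)$, define
\begin{equation}\label{eq:integrands}
    e_X(g)=p_*^{C_G(g)}(\EE_g),\qquad
    m_X(g)=\sum_F\LL^{\alpha(g)|_F}\sum_I\big[(F\cap D_I)/C_G(g)\big]\prod_{i\in I}(c_i-1).
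\end{equation}
Here $F$ runs over the minimal nonempty $C_G(g)$-invariant unions of components of $X^g$. The exponents of $q$ in $e_X(g)$ are integers, because $g$ acts by $e^{-2\pi ir}$ on the coefficient of $q^r$ in $\EE_g$.

\begin{lemma}[The integrands are constructible]\label{lem:cells}
Let $K'$ be a closed subgroup of $K$. There are finitely many connected semialgebraic sets $\sigma\subset K'$ whose union meets every conjugacy class of $K'$ and which have the following properties.
\begin{enumerate}
\item[(i)] The closed subgroup $A_\sigma$ generated by $\sigma$ is abelian, and $X^g$ and $C_G(g)$ are independent of $g\in\sigma$.
\item[(ii)] The function $\alpha(g)$ takes rational values and is independent of $g\in\sigma$.
\item[(iii)] The $A_\sigma$-invariant part of $\EE_g$ is independent of $g\in\sigma$.
\end{enumerate}
In particular, $e_X$ and $m_X$ are constructible class functions on $K$. They take values in $G_0(Y)((y^{1/N}))[[q]]$, for some $N$, and in $\mathcal M$, respectively.
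\end{lemma}
\begin{proof}
There are finitely many closed abelian subgroups $A\subset K'$ whose union meets every conjugacy class \cite[Section~IV.4]{BtD}. Embed $X$ equivariantly in $\PP(V)$ for a faithful representation $V$ of $G$, and let $\Psi$ be the set of weights of $A$ in $\operatorname{End}V$. Partition $A$ according to which members of $\Psi$ take the value $1$, and let the sets $\sigma$ be the connected components of the parts. The decomposition of $V$ into eigenspaces is constant on $\sigma$, which gives (i).

Every weight of $A_\sigma$ in $T_X|_{X^g}$ or in $\g$ is the restriction of a member of $\Psi$. The same holds for $\OO(D_i)$, whose weight at a fixed point is trivial off $D_i$ and is a normal weight on $D_i$. So each weight that occurs is either trivial or of the form $g\mapsto e^{2\pi i\theta(g)}$ with $\theta\colon\sigma\to(0,1)$ continuous. The set $\sigma$ is open in $A_\sigma$. The derivative of $\alpha(g)$ along a one-parameter subgroup of $A_\sigma$ is the left side of \eqref{eq:balanced}, so $\alpha(g)$ is constant on $\sigma$. It is rational because $\sigma$ contains elements of finite order.

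Finally, expand $y^{-\alpha(g)}\EE_g$ into monomials in the exterior and symmetric powers of the $A_\sigma$-weight bundles. The list of monomials does not depend on $g\in\sigma$, and the exponent of $q$ in each of them is continuous in $g$. If $A_\sigma$ acts trivially on a monomial, then this exponent is an integer and hence is constant. This proves (iii). Since $A_\sigma\subset C_G(g)$ acts trivially on $X^g$, only these monomials contribute to $e_X(g)$.
\end{proof}

\begin{definition}[Orbifold elliptic class and orbifold motive]\label{def:invariants}
For a crepant model $(X,G,D)$, set
\[
    \Ell^{orb}(X,G,D)=\int_{\Cl{K}}e_X(g)\,d\chi([g]),\qquad
    \Mot^{orb}(X,G,D)=\int_{\Cl{K}}m_X(g)\,d\chi([g]).
\]
\end{definition}

Maximal compact subgroups are conjugate, so the choice of $K$ does not matter. Neither invariant changes if we add a boundary divisor with $a_i=1$ or split some $D_i$ into disjoint invariant pieces.

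\begin{remark}\label{rem:classical}
For a model with trivial group, $\Mot^{orb}$ is by definition the stringy motive of $(Y,\Delta)$. Its image under $E$ is Batyrev's function $E_{st}$, whose limit at $u=v=1$ is the stringy Euler characteristic $\chi_{st}$ \cite{Batyrev}. If in addition $Y$ is projective, then $y^{-d/2}$ times the holomorphic Euler characteristic of $\Ell^{orb}$ is the singular elliptic genus $\Ell(Y,\Delta;y,q)$ of \cite{BL1}, expanded at $y=0$. This follows from Riemann--Roch and the product formula for the theta function. For finite $G$, the integrals are finite sums, and they give the orbifold invariants of \cite{Batyrev,BL1,BL2}.
\end{remark}

As for the Euler characteristics in \cite{FS}, independence of the presentation is a consequence of Fubini's theorem.

\begin{proposition}[Morita invariance]\label{prop:morita}
Suppose that the quotient stacks of two crepant models are isomorphic over $Y$ by an isomorphism that preserves the boundary and its coefficients. Then the models have the same $\Ell^{orb}$ and the same $\Mot^{orb}$.
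\end{proposition}
\begin{proof}
Let the two actions be $(X_1,G_1)$ and $(X_2,G_2)$, and let $X$ be the fiber product of $X_1$ and $X_2$ over the common stack. It is a crepant model with group $G_1\times G_2$ and is a principal $G_2$-bundle over $X_1$. By symmetry, it suffices to compare $X$ with $X_1$.

Let $g_1\in K_1$ and $x\in X_1^{g_1}$. For each lift $\tilde x\in X$ of $x$, there is a unique $g_2\in G_2$ such that $(g_1,g_2)$ fixes $\tilde x$. This element lies in a compact subgroup, so we may choose $\tilde x$ with $g_2\in K_2$. The eigenbundles of $g_1$ in any associated vector bundle have locally constant rank. Since characters separate the conjugacy classes of $K_2$, the class $[g_2]\in\Cl{K_2}$ is a well-defined locally constant function of $x$. Thus
\[
    \big[X_1^{g_1}/C_{G_1}(g_1)\big]=\coprod_{[g_2]}\big[X^{(g_1,g_2)}/C_{G_1}(g_1)\times C_{G_2}(g_2)\big]
\]
as stacks, with finitely many nonempty terms. The classes $\TT$, $\TT^{\log}$, and $\OO(D_i)$ on $X$ are pulled back from $X_1$. Hence $e_{X_1}(g_1)=\sum_{[g_2]}e_X(g_1,g_2)$, and similarly for $m$. Apply Fubini's theorem to the projection onto $\Cl{K_1}$.
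\end{proof}

\section{The orbifold elliptic class as an invariant of the quotient}\label{sec:main}

In this section, we prove that all crepant models of $(Y,\Delta)$ have the same invariants.

\subsection{Removing the unstable locus}

Let $(X,G,D)$ be a crepant model and $\mathcal L$ a $G$-line bundle on $X$. Over $Y^\circ$ the bundle $\mathcal L$ descends, so all points there are semistable. It follows that $X^{ss}$, with the restriction of $D$, is again a crepant model.

\begin{theorem}[Unstable points do not contribute]\label{thm:unstable}
The models $(X,G,D)$ and $(X^{ss},G,D|_{X^{ss}})$ have the same $\Ell^{orb}$ and the same $\Mot^{orb}$.
\end{theorem}
\begin{proof}
\emph{Step 1: reduction to a Levi subgroup.}
Let $S=G\times_PZ^+$ be a stratum of some $X'=X_j$ in \eqref{eq:KN}. After conjugating, we may assume that $\lambda(\Sp^1)\subset K$. Then $K_L=K\cap L$ is a maximal compact subgroup of $L$, and $G/P=K/K_L$.

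Fix $g\in K$. The $C_K(g)$-orbits on $(K/K_L)^g$ correspond, through $kK_L\mapsto k^{-1}gk$, to the classes $[h]\in\Cl{K_L}$ that map to $[g]$. These orbits are open and closed. They are therefore finite in number and coincide with the orbits of the complexification $C_G(g)$. Projecting $S^g$ to $(G/P)^g$, we see that $S^g$ is a disjoint union indexed by these classes. After translation by $k^{-1}$, the piece indexed by $[h]$ is
\[
    C_G(h)\times_{C_P(h)}(Z^+)^h.
\]
This is a stratum of the $C_G(h)$-variety $(X')^h$, with data $\lambda$, $Z^h$, $C_L(h)$, $N_\pm^h$, and $\uu^h$. Here a superscript $h$ on a bundle denotes the $h$-invariant part of its restriction to $Z^h$.

Let $\nu_h$ be the class of Lemma~\ref{lem:local} for this stratum, and put
\[
    \varphi(h)=p_*^{C_L(h)}\big(\EE_h|_{Z^h}\cdot\nu_h\big).
\]
The local cohomology sequences for the chain $X_0^g\subset\dots\subset X_n^g$ show that $e_X(g)-e_{X^{ss}}(g)$ is the sum over all strata of $\sum_{[h]\mapsto[g]}\varphi(h)$. By additivity, $m_X(g)-m_{X^{ss}}(g)$ is the same sum with $\varphi$ replaced by
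\[
    \psi(h)=\sum_F\LL^{\alpha(h)|_F}\sum_I\big[(F^+\cap D_I)/C_P(h)\big]\prod_{i\in I}(c_i-1).
\]
Here $F$ runs over the minimal nonempty $C_L(h)$-invariant unions of components of $Z^h$, and $F^+$ is the part of $(Z^+)^h$ over $F$.

Apply Lemma~\ref{lem:cells} with $K'=K_L$. On each set $\sigma$, the class $\nu_h$ is constant and $A_\sigma$ acts trivially on it. Hence $\varphi$ and $\psi$ are constructible class functions on $K_L$. By Fubini's theorem for $\Cl{K_L}\to\Cl{K}$, it suffices to prove that both have integral zero over $\Cl{K_L}$.

Write $h_\epsilon=h\lambda(e^{2\pi i\epsilon})$. Since $\lambda$ is central in $L$ and acts trivially on $Z$, we have $Z^{h_\epsilon}=Z^h$ and $C_L(h_\epsilon)=C_L(h)$. For small $\epsilon\ne0$, the element $h_\epsilon$ has no nonzero invariants in $N_\pm$ or $\uu$, and so $\nu_{h_\epsilon}=1$. We will show that
\begin{equation}\label{eq:onesided}
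    \varphi(h_\epsilon)=\varphi(h)\quad\text{and}\quad\psi(h_{-\epsilon})=\psi(h)\qquad\text{for small }\epsilon>0.
\end{equation}
The theorem then follows from Lemma~\ref{lem:circle}, applied to $\lambda$ and to $\lambda^{-1}$.

\emph{Step 2: the elliptic class.}
We work on $Z^h$. For a virtual bundle $E$, let $E^h_+$ and $E^h_-$ be the parts of $E^h$ of positive and negative $\lambda$-weight. Let $\tau$ be the multiplicative operator that multiplies a class of $\lambda$-weight $k$ by $q^{-k\epsilon}$.

Replacing $h$ with $h_\epsilon$ moves the weight $k$ part of $E_s$ from the index $s$ to the index $s+k\epsilon$. If $s\ne0$, then the sign of the index does not change, and the corresponding factors of $S_h$ and $\Theta_h$ are replaced with their images under $\tau$. The parts with $s=0$ and $k\ne0$ do not occur in $S_h$, but they do occur in $S_{h_\epsilon}$. By \eqref{eq:tangent}, we have $\TT^h_+=N_+^h-\uu^h$ and $\TT^h_-=N_-^h$. Therefore
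\begin{equation}\label{eq:bosons}
    S_{h_\epsilon}(\TT)=\tau\Big(S_h(\TT)\,\Sym\big((N_+^h)^*\big)\,\Lambda_{-1}\big((\uu^h)^*\big)\,\Sym(N_-^h)\Big).
\end{equation}
In $\Theta_h(E;z)$, the only factor that moves from the first product to the second is that of $E_-^h$. Moreover,
\[
    \age_{h_\epsilon}(E)=\age_h(E)+\epsilon\wt_\lambda(\det E)+\rk E_-^h.
\]
A vector bundle $B$ of rank $r$ satisfies $z^r\Lambda_{-z^{-1}}(B)=(-1)^r\det(B)\Lambda_{-z}(B^*)$. So if $E_-^h$ is the class of a vector bundle, then
\begin{equation}\label{eq:fermions}
    \Theta_{h_\epsilon}(E;z)=z^{\epsilon\wt_\lambda(\det E)}\;\tau\Big((-1)^{\rk E_-^h}\det(E_-^h)\,\Theta_h(E;z)\Big).
\end{equation}

This hypothesis is clear for $E=\OO(D_i)-\OO$. It also holds for $E=\TT^{\log}$. Indeed, $\g$ acts by vector fields tangent to the boundary, which gives a map from $\g$ to the logarithmic tangent bundle. At points of $Z$, this map is injective on the negative weight part of $\g$, because $S$ fibers over $G/P$. So the negative weight part of $\TT^{\log}$ is the class of a quotient bundle.

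Now multiply \eqref{eq:bosons} by the identities \eqref{eq:fermions} for the remaining factors in \eqref{eq:sector}. By \eqref{eq:log}, the classes $E_-^h$ add up to $N_-^h$. By \eqref{eq:balanced}, the product of the factors $z^{\epsilon\wt_\lambda(\det E)}$ is $1$. We obtain
\[
    \EE_{h_\epsilon}|_{Z^h}=\tau\big(\EE_h|_{Z^h}\cdot\nu_h\big).
\]
This is an identity between series in which only finitely many terms have a given $\lambda$-weight and given exponents of $q$ and $y$. Only terms of $\lambda$-weight zero contribute to $p_*^{C_L(h)}$, and $\tau$ fixes those terms. Hence $\varphi(h_\epsilon)=\varphi(h)$.

\emph{Step 3: the motive.}
Fix $F$. Let $J$ be the set of $i$ such that $h$ acts trivially on $\OO(D_i)|_F$ and $\lambda$ acts on it with positive weight. Then $F\subset D_i$ for each $i\in J$. The set $F^+\cap D_I$ is the attracting set of $F\cap D_I$ in the smooth variety $(D_I\cap X')^h$, and its fibers have dimension $\rk N_+^h-|I\cap J|$. By \eqref{eq:BB},
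\[
    \big[(F^+\cap D_I)/C_P(h)\big]=\LL^{\rk N_+^h-\dim\uu^h-|I\cap J|}\big[(F\cap D_I)/C_L(h)\big].
\]
The variety $F\cap D_I$ depends only on $I\smallsetminus J$, and
\[
    1+\LL^{-1}(c_i-1)=\LL^{a_i-1}\big(1+(c_i-1)\big).
\]
Summing first over $I\cap J$, we find that the term of $\psi(h)$ indexed by $F$ is
\[
    \LL^{\alpha'}\sum_I\big[(F\cap D_I)/C_L(h)\big]\prod_{i\in I}(c_i-1),
    \qquad
    \alpha'=\alpha(h)|_F+\rk N_+^h-\dim\uu^h+\sum_{i\in J}(a_i-1).
\]
On the other hand, $\age_{h_{-\epsilon}}(E)=\age_h(E)-\epsilon\wt_\lambda(\det E)+\rk E_+^h$. Together with \eqref{eq:balanced}, this gives $\alpha(h_{-\epsilon})|_F=\alpha'$. For the element $h_{-\epsilon}$, we have $F^+=F$ and $C_P(h_{-\epsilon})=C_L(h)$. The displayed expression is therefore also the term of $\psi(h_{-\epsilon})$ indexed by $F$. This completes the proof of \eqref{eq:onesided}.
\end{proof}

\subsection{Blow-ups and root constructions}

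Let $(X,G,D)$ be a crepant model. Let $C\subset X$ be a smooth closed invariant subvariety of codimension $c\ge1$ that has normal crossings with the boundary, and let $\mathcal I$ be its ideal sheaf. We assume that $G$ permutes the components of $C$ transitively. Disjoint closed invariant sets have disjoint images in $X\git G$, so a general center can be treated one orbit of components at a time. For an integer $r\ge1$, put
\[
    M=\operatorname{Spec}_X\OO_X[t,\,t^{-r}\mathcal I].
\]
The grading by powers of $t$ gives an action of $G\times\C^*$ on $M$, and the projection $\pi\colon M\to X$ is a good quotient by $\C^*$.

Choose local coordinates $x_j$ on $X$ in which $C=\{x_1=\dots=x_c=0\}$ and the $D_i$ are coordinate hyperplanes. Then $M$ is smooth, with coordinates $t$, $x_j'=t^{-r}x_j$ for $j\le c$, and $x_j$ for $j>c$. Let $D_0'=\{t=0\}$. Let $D_i'=\pi^*D_i-rD_0'$ if $C\subset D_i$, and let $D_i'=\pi^*D_i$ otherwise. These are smooth invariant divisors that meet transversally. The form $t^{-1}dt\wedge dx_1\wedge dx_2\wedge\cdots$ vanishes to order $rc-1$ along $D_0'$. Hence $M$, with the divisor $\sum_{i\ge0}(1-a_i)D_i'$, is a crepant model if we set
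\begin{equation}\label{eq:a0}
    a_0=r\Big(c+\sum_{i:\,C\subset D_i}(a_i-1)\Big).
\end{equation}
This number is positive because at most $c$ of the $D_i$ contain $C$.

The two generating characters of $\C^*$ define two semistable loci in $M$. One of them is $\{t\ne0\}=X\times\C^*$. The other, which we denote by $M^-$, is the locus where some $G$-invariant section of $t^{-rn}\mathcal I^n$ with $n>0$, defined locally on $X\git G$, does not vanish. We call the crepant model $M^-$ the \emph{modification of order $r$ along $C$}.

For $r=1$, the stack $[M^-/G\times\C^*]$ is the saturated blow-up of $[X/G]$ along $[C/G]$ in the sense of \cite{ER}. If all isotropy groups of $X$ are finite, then every point of the blow-up is semistable. In that case, the modification of order $r$ is the ordinary blow-up followed by the $r$th root construction along the exceptional divisor. In particular, taking $c=1$ gives the root construction along $C$.

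\begin{proposition}[Invariance under modifications]\label{prop:blowup}
A modification changes neither $\Ell^{orb}$ nor $\Mot^{orb}$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:unstable}, both $M^-$ and $X\times\C^*$ have the same invariants as $M$. By Proposition~\ref{prop:morita}, $X\times\C^*$ has the same invariants as $X$.
\end{proof}

\subsection{The McKay correspondence}

We can now prove the main result. When $Y$ is projective, we write $\ind^G(X,E)=\sum_j(-1)^j\dim H^j(X,E)^G$.

\begin{theorem}[McKay correspondence for reductive groups]\label{thm:main}
Suppose that $(Y,\Delta)$ has a crepant model $(X,G,D)$. Then it has a crepant model with trivial group, and all of its crepant models have the same $\Ell^{orb}$ and the same $\Mot^{orb}$. In particular, $\Mot^{orb}(X,G,D)$ is the stringy motive of $(Y,\Delta)$, and if $Y$ is projective, then
\[
    \Ell(Y,\Delta;y,q)=y^{-d/2}\int_{\Cl{K}}\ind^{C_G(g)}(X^g,\EE_g)\,d\chi([g]).
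\]
\end{theorem}
\begin{proof}
We first simplify the given model by modifications. By Proposition~\ref{prop:blowup}, they preserve both invariants.

Suppose that some isotropy group is infinite, and let $C$ be the locus where the dimension of the isotropy group is maximal. By \cite[Theorem~2.11]{ER}, which extends \cite{Kirwan2}, $C$ is smooth and closed, and the maximal dimension of an isotropy group drops after the saturated blow-up along $C$. We check that $C$ has normal crossings with the boundary. A point of $C$ has a closed orbit and a reductive isotropy group $H$. On an \'etale slice \cite{Luna1}, we may choose equivariant coordinates that include semi-invariant equations for the $D_i$ through that point. In these coordinates, $C$ is the subspace fixed by the identity component of $H$, as required. After finitely many modifications of order $1$, all isotropy groups are therefore finite.

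Next, apply functorial principalization \cite[Theorem~3.35]{Kollar} to the ideal of the locus where the action is not free. It gives a sequence of blow-ups, with smooth invariant centers that have normal crossings with the boundary, after which this locus lies in the boundary. The isotropy group of a point now acts faithfully on the sum of the normal lines of the $D_i$ through that point. Indeed, the fixed locus of an element that acts trivially on these lines is not contained in the boundary. So all isotropy groups are abelian.

The quotient stack is now a smooth separated Deligne--Mumford stack with abelian, generically trivial isotropy. Bergh's theorem \cite[Theorem~1.2]{Bergh} provides a sequence of blow-ups along smooth centers that have normal crossings with the boundary, and of root constructions along boundary divisors, with the following outcome. The coarse space $\widetilde Y$ is smooth, the images $\widetilde D_i$ of the boundary divisors are smooth and meet transversally, and the stack is obtained from $\widetilde Y$ by root constructions of some orders $r_i$ along the $\widetilde D_i$. Every step in this sequence is a modification. In particular, $\widetilde Y$ is the good quotient of a crepant model and so is projective over $Y$.

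Put $\widetilde D=\sum_i(1-a_i/r_i)\widetilde D_i$. By \eqref{eq:a0} with $c=1$, the triple $(\widetilde Y,\{1\},\widetilde D)$ is a crepant model, and its modifications of orders $r_i$ along the $\widetilde D_i$ present the stack and boundary just obtained. By Propositions~\ref{prop:morita} and \ref{prop:blowup}, it has the same invariants as $(X,G,D)$.

It remains to compare two models with trivial group, for which we argue as in \cite{BL1}. By principalization, we may assume that one of them maps to the other, that this map is an isomorphism over an open set $U$, and that both boundaries are the complement of $U$. By weak factorization \cite{AKMW,AT}, the map is a composite of blow-ups and blow-downs of smooth varieties that are projective over its target. In each of these varieties, the complement of $U$ is a simple normal crossing divisor, and the centers are smooth, lie in this divisor, and have normal crossings with it. With the crepant pullback of the boundary of the target, each variety is a crepant model. Proposition~\ref{prop:blowup} applies to every step. The last assertions of the theorem follow from Remark~\ref{rem:classical}.
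\end{proof}

With Example~\ref{ex:models}, this proves \eqref{eq:introEll} and \eqref{eq:introMot}. A projective crepant resolution is itself a crepant model, so we also have the following.

\begin{corollary}[Crepant resolutions]\label{cor:crepant}
Let $(X,G,0)$ be a crepant model of $(Y,0)$, and let $\widetilde Y\to Y$ be a projective crepant resolution. Then $[\widetilde Y]\in\mathcal M$ is given by \eqref{eq:introMot}. If $Y$ is projective, then the elliptic genus of the manifold $\widetilde Y$ is given by \eqref{eq:introEll}.
\end{corollary}

\subsection{Examples}

We illustrate the theorem with three quotients whose invariants can be checked by other means.

\begin{example}\label{ex:conifold}
Let $\C^*$ act on $\C^4$ with weights $(1,1,-1,-1)$, so that $Y$ is the ordinary double point. An element $g\ne1$ of the circle fixes only the origin and has age $2$, and these elements form an open interval. Thus
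\[
    \Mot^{orb}=\frac{\LL^4}{\LL-1}-\frac{\LL^2}{\LL-1}=\LL^3+\LL^2.
\]
This is the class of a small resolution, and it gives $\chi_{st}(Y)=2$. The invariant of \cite{GLM,FS}, applied to the zero fiber of the moment map, is $\chi(Y)-\chi(\mathrm{pt})=0$. It uses the orbit space of each sector in place of the stack.
\end{example}

\begin{example}\label{ex:SL2}
Let $\mathrm{SL}_2$ act on $(\C^2)^n$ with $n\ge3$, so that $Y$ is the cone over the Grassmannian $\mathrm{Gr}(2,n)$. The conjugacy classes of $\mathrm{SU}(2)$ form an interval with endpoints $\pm1$. The identity, the interior, and $-1$ contribute, in this order,
\[
    \frac{\LL^{2n}}{\LL^3-\LL}-\frac{\LL^{n-1}}{\LL-1}+\frac{\LL^n}{\LL^3-\LL}
    =\LL^n\,\frac{\LL^{n-1}-1}{\LL^2-1}.
\]
Blowing up the vertex, which gives a divisor of log discrepancy $n$, yields the same answer. In particular, $\chi_{st}(Y)=(n-1)/2$.
\end{example}

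\begin{example}
Let $X$ be the semistable locus in $(\PP^1)^{2n}$, with $n\ge3$, for $G=\mathrm{PGL}_2$ and the symmetric polarization. A rotation $g\ne1$ fixes $\binom{2n}{n}$ points of $X$. Each has isotropy group $\C^*$, and there $\TT=(n-1)(w+w^{-1})-1$, where $w$ is the standard character. Put $\vartheta(x)=\prod_{k\ge0}(1-xq^k)(1-x^{-1}q^{k+1})$. Each $C_G(g)$-orbit of fixed points contributes
\[
    \kappa=\frac{y^{n-1}\prod_{k\ge1}(1-q^k)^2}{\vartheta(y)}\;
    \operatorname{CT}_\zeta\left(\frac{\vartheta(y\zeta)\,\vartheta(y^{-1}\zeta)}{\vartheta(\zeta)^2}\right)^{n-1},
\]
where the constant term is taken in the annulus $|q|<|\zeta|<1$. The centralizer of a half-turn exchanges the fixed points in pairs, and the other nontrivial classes form an open interval. Therefore
\[
    y^{d/2}\Ell(Y;y,q)=\ind^G(X,\EE_1)-\frac12\binom{2n}{n}\kappa.
\]
At $q=0$, the first term is the equivariant Poincar\'e series of $X$, with $y$ in degree two \cite{Teleman}. For $n=3$ this series is $\big((1+y)^5-15y^3-6y^4-y^5\big)/(1-y)$ by \cite{Kirwan1}, and $\kappa=y^2/(1-y)$. The total is $1+6y+6y^2+y^3$, which is the Poincar\'e polynomial of a small resolution of the Segre cubic $Y$.
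\end{example}

\section{Stringy Euler characteristics of linear quotients}\label{sec:linear}

In this section, $G$ is connected and $V$ is a representation with trivial determinant. We assume that $V$ is \emph{generic}, meaning that the points with closed orbit and trivial isotropy group form an open set whose complement has codimension at least two. Then $K_{V\git G}$ is trivial, and $(V,G,0)$ is a crepant model of $(V\git G,0)$.

Let $T\subset K$ be a maximal torus with character lattice $\Gamma$ and Weyl group $W$. Let $\Phi^+$ be a set of positive roots and $\rho$ half of their sum. The letter $\beta$ runs over the weights of $V$, with multiplicity, and $e^\beta$ denotes the corresponding function on $T$. We write $\LL$ also for $E(\LL)=uv$.

\subsection{A formula in terms of weights}

Put $\langle e^{2\pi is}\rangle=s$ for $0<s\le1$. For $g\in T$, let
\[
    b(g)=\sum_\beta\langle e^\beta(g)\rangle=\age_g(V)+\dim V^g.
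\]

\begin{theorem}[$E_{st}$ of a linear quotient]\label{thm:weights}
With determinants taken on $\Gamma_\R$,
\[
    E_{st}(V\git G)=\frac{\LL^{-|\Phi^+|}}{|W|}\sum_{w\in W}\frac{\sgn(w)}{\det(\LL-w)}\int_{T^w}e^{\rho-w\rho}(g)\,\LL^{b(g)}\,d\chi(g).
\]
\end{theorem}
\begin{proof}
Fix $g\in T$. Let $H=C_G(g)$, let $W_g$ be the stabilizer of $g$ in $W$, and let $\Phi_g^+$ be the set of positive roots that are trivial on $g$. We have
\[
    E([\mathrm{pt}/H])=\LL^{-\dim H}\sum_k\dim H^{2k}(BH;\R)\,\LL^{-k},
    \qquad H^*(BH;\R)=(\Sym\Gamma_\R)^{W_g}.
\]
The group $W_g$ acts on the product of the roots in $\Phi_g^+$ by a sign character $\varepsilon_g$. Multiplication by this product identifies the invariant polynomials with those that transform by $\varepsilon_g$. Molien's formula therefore gives
\[
    E([\mathrm{pt}/H])=\frac{\LL^{-|\Phi_g^+|}}{|W_g|}\sum_{w\in W_g}\frac{\varepsilon_g(w)}{\det(\LL-w)}.
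\]
An element $w$ multiplies the function $\prod_{\gamma\in\Phi^+}(1-e^{-\gamma})$ by $\sgn(w)e^{\rho-w\rho}$. The leading Taylor term of this function at $g$ is a multiple of the product of the roots in $\Phi_g^+$. Hence $\varepsilon_g(w)=\sgn(w)e^{\rho-w\rho}(g)$. Since $\age_g(\g)=|\Phi^+|-|\Phi_g^+|$, we obtain
\[
    E\big(m_V(g)\big)=\frac{\LL^{b(g)-|\Phi^+|}}{|W_g|}\sum_{w\in W_g}\frac{\sgn(w)\,e^{\rho-w\rho}(g)}{\det(\LL-w)}.
\]
The fiber of $T\to\Cl{K}$ through $g$ has $|W|/|W_g|$ points. The result follows from Fubini's theorem and Theorem~\ref{thm:main}.
\end{proof}

\subsection{Counting irreducible representations}

Following \cite{SVdB}, we call $V$ \emph{quasi-symmetric} if the weights on each line through the origin add up to zero. Every self-dual representation has this property. Consider the $W$-invariant zonotope
\[
    \Pi=\sum_\beta[0,\beta/2]\subset\Gamma_\R.
\]
Let $\vol(\Pi^w)$ be the volume of its $w$-fixed part, normalized by the lattice $\Gamma^w$. A point has volume $1$.

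\begin{theorem}[$\chi_{st}$ of a quasi-symmetric quotient]\label{thm:volume}
If $V$ is generic and quasi-symmetric, then
\[
    \chi_{st}(V\git G)=\frac1{|W|}\sum_w\sgn(w)\vol(\Pi^w),
\]
where the sum runs over those $w\in W$ that fix a point of $\rho+\Gamma$.
\end{theorem}
\begin{proof}
For each line $\ell$ that contains a nonzero weight, choose a generator $\gamma_\ell$ of $\ell\cap\Gamma$. Write the nonzero weights on $\ell$ as $k_j\gamma_\ell$. Since $\sum_jk_j=0$, the function $b_\ell(z)=\sum_j\langle z^{k_j}\rangle$ is a step function on the circle. The Euler integral of a step function $f$ on the circle is $\sum_z\big(f(z)-\frac12f(z+)-\frac12f(z-)\big)$. Hence
\[
    \int_{\Sp^1}b_\ell\,d\chi=n_\ell,\qquad\text{where }n_\ell=\tfrac12\sum_j|k_j|.
\]
Note that $\Pi$ is a translate of $\sum_\ell[0,n_\ell\gamma_\ell]$.

Fix $w$, let $k=\dim T^w$, and let $\operatorname{pr}\colon\Gamma_\R\to\Gamma_\R^w$ be the $w$-invariant projection. The character lattice of the identity component of $T^w$ is $\operatorname{pr}\Gamma$. Expand
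\[
    \LL^{b(g)}=\LL^{\dim V^T}\sum_J\prod_{\ell\in J}\Big(\LL^{b_\ell(e^{\gamma_\ell}(g))}-1\Big)
\]
as a sum over sets $J$ of lines, and integrate over one component of $T^w$. The term indexed by $J$ is pulled back along the map to $(\Sp^1)^J$ given by the $\gamma_\ell$. If the vectors $\operatorname{pr}\gamma_\ell$ with $\ell\in J$ do not span, then the fibers of this map are unions of tori of positive dimension, and the integral vanishes. If they form a basis, then the map is a covering, and its degree is the absolute value of their determinant in the lattice $\operatorname{pr}\Gamma$. Terms with $|J|>k$ vanish to order greater than $k$ at $\LL=1$. By the volume formula for zonotopes \cite{Shephard} and the equality $\operatorname{pr}\Pi=\Pi^w$, the integral over each component is
\[
    [\operatorname{pr}\Gamma:\Gamma^w]\vol(\Pi^w)\,(\LL-1)^k+O\big((\LL-1)^{k+1}\big).
\]

The character group of $T^w$ is $\Gamma/(1-w)\Gamma$. The character $e^{\rho-w\rho}$ is locally constant on $T^w$, and it is trivial exactly when $w$ fixes a point of $\rho+\Gamma$. Its sum over the components is $|\pi_0(T^w)|$ in that case and is zero otherwise.

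Finally, let $\Gamma'=\Gamma\cap(1-w)\Gamma_\R$. The leading coefficient of $\det(\LL-w)$ at $\LL=1$ is
\[
    [\Gamma':(1-w)\Gamma']=[\Gamma':(1-w)\Gamma]\,[\Gamma:\Gamma'+\Gamma^w]=|\pi_0(T^w)|\,[\operatorname{pr}\Gamma:\Gamma^w].
\]
Substituting these values into Theorem~\ref{thm:weights} and letting $\LL\to1$ completes the proof.
\end{proof}

\begin{corollary}[$\chi_{st}$ counts irreducible representations]\label{cor:count}
Let $V$ be generic and quasi-symmetric, and let $\delta\in\Gamma_\R^W$. Suppose that the boundary of $\delta-\rho+\Pi$ contains no point of $\Gamma$. Then $\chi_{st}(V\git G)$ is the number of irreducible representations of $G$ whose highest weight lies in $\delta-\rho+\Pi$.
\end{corollary}
\begin{proof}
Adding $\rho$ identifies these highest weights with the free $W$-orbits in $\Omega=(\rho+\Gamma)\cap(\delta+\Pi)$. Every nontrivial stabilizer contains a reflection, so the number of free orbits is $|W|^{-1}\sum_w\sgn(w)|\Omega^w|$.

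We have $\Pi^w=\sum[0,\beta'/2]$, where $\beta'$ runs over the sums of the $w$-orbits of weights. The vectors $\beta'$ lie in $\Gamma^w$ and add up to zero on each line. So $\Pi^w$ is a translate of a lattice zonotope, and it is tiled by translates of lattice parallelepipeds \cite{Shephard}. Almost every translate of $\Pi^w$ therefore contains exactly $\vol(\Pi^w)$ points of $\Gamma^w$. The same then holds for every translate that has no lattice point on its boundary. If $(\rho+\Gamma)^w$ is nonempty, it is a coset of $\Gamma^w$, and so $|\Omega^w|=\vol(\Pi^w)$. Otherwise $\Omega^w$ is empty. Now apply Theorem~\ref{thm:volume}.
\end{proof}

\begin{remark}
Suppose that $\delta$ is small and that the set of representations in Corollary~\ref{cor:count} is nonempty. \v{S}penko and Van den Bergh \cite{SVdB} proved that the corresponding modules of covariants define a noncommutative crepant resolution of $V\git G$. The stringy Euler characteristic is expected to agree with the Euler characteristic of such a resolution, which here is the number of these modules; see \cite{VdB,DeDeyn}. The corollary confirms this expectation whether or not a commutative crepant resolution exists. Our hypothesis is somewhat stronger than that of \cite{SVdB}, which excludes only dominant weights from the boundary. In Example~\ref{ex:SL2} with $n$ odd, the representations counted are $\Sym^j\C^2$ for $0\le j\le(n-3)/2$.
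\end{remark}

\end{document}
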